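\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\wind}{{\rm wind}}
\newcommand{\psum}{\sideset{}{'}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{proof}{\noindent{\bf Proof:}\hspace*{1em}}
 {\hspace*{\fill}$\square$\medskip}

\begin{document}
\title{Dimers, Tilings and Trees\\ in an Ergodic Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kenyon and Sheffield \cite{KS} attached a planar Markov chain and a tiling by
convex polygons to a finite or periodic bipartite planar graph with generic
weights, and classified these objects in the periodic case. We extend the
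correspondence to periodic graphs with arbitrary stationary ergodic weights
having integrable logarithms.

The Markov chains come from stationary discrete analytic functions, which we
classify. Such a function exists with a given exponential growth rate exactly
when that rate is an extreme point of the dimer free energy. All functions
with that rate lie in a space of dimension at most two, determined by the
weights. The spanning forests of the chain give dimer configurations whose
slope is the gradient of the free energy, and every slope in the interior of
the Newton polygon is realized by a stationary tiling.
\end{abstract}

\section{Introduction}

Temperley's bijection \cite{Temp} and its extension in \cite{KPW} turn the
spanning trees of a planar graph into dimer coverings of a bipartite graph.
Kenyon and Sheffield \cite{KS} found a converse. From a finite bipartite planar
graph with generic weights they built a T-graph: a tiling by convex polygons
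whose skeleton carries a Markov chain, the spanning forests of which correspond
to dimer coverings \cite[Theorems 3.4 and 4.6]{KS}. The ingredients are null
vectors of the Kasteleyn matrix, or discrete analytic functions. For generic
periodic weights they proved that the almost periodic ones span a space of
dimension zero or two \cite[Theorem 5.1]{KS}, so that the chain is essentially
unique.

Periodic weights were then treated without genericity in \cite{KOS}. The growth
rates of quasi-periodic discrete analytic functions fill the amoeba of a
Harnack curve, and the free energy is its Ronkin function. T-graphs were later
recognized as projections of t-embeddings \cite{KLRR,CLR}. These were
constructed for periodic weights in the liquid phase in \cite{KLRR}, and for
non-degenerate finite graphs by Galashin \cite{Gal}. Basok, Laslier and
Russkikh \cite{BaLR} construct them from stationary measures on T-graphs.
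For random weights there is no spectral curve to work with, although layered
weights \cite{MT} and certain integrable ones \cite{DV} have been analyzed.

Here we carry the construction and the classification over to all stationary
ergodic weights with integrable logarithms. No independence, mixing,
boundedness or genericity is assumed. Almost periodicity is replaced by
stationarity up to a scalar factor. The role of the amoeba is taken by the set
of extreme points of the quenched free energy, and the bound two on the
dimension survives. Theorem \ref{main} is the precise statement. The periodic
theory of \cite{KOS} is used to start the construction.

The closest earlier results in a general random environment concern directed
polymers. A positive solution of the polymer recursion on $\Z^2$ is, after a
change of signs, a discrete analytic function on the honeycomb lattice, with
slope at a corner of the Newton polygon. Existence and uniqueness of stationary
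solutions of that kind (Busemann functions) are studied in \cite{JR,JRS}. At
other slopes the functions oscillate and there is no positivity to use. We
count their zeros instead.

Section \ref{chains} constructs the Markov chain and relates it to the free
energy. Section \ref{pairs} compares two and three stationary functions.
Section \ref{construct} gives the classification, and Section \ref{tilings}
the tilings.

\section{Definitions}

\subsection{Graphs and weights}

Let $G$ be a connected simple bipartite graph in the plane, invariant with its
coloring under $\Z^2$, with finitely many vertices per period and with faces
bounded by simple cycles. We write $b,w,v$ for black vertices, white vertices
and faces. Each is given a position in $\R^2=\C$, periodically, and the same
letter denotes that position. The symbol $\sum'$ is a sum over one period,
$\Lambda_n=[0,n)^2$, and $C$ denotes constants depending only on $G$.

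We assume that $G$ is {\bf non-degenerate}:
\begin{enumerate}
\item[(a)] some periodic function $\omega>0$ on edges sums to $1$ at each vertex;
\item[(b)] each non-empty finite set $S$ of vertices of one color has at least
$|S|+2$ neighbors.
\end{enumerate}
These are the periodic forms of the hypotheses ``no unused edges'' and ``no
$1$-cuts'' of \cite[Theorem 4.6]{KS}. They hold for the square and honeycomb
lattices.

The {\bf weights} $\nu(e)>0$ are random. Their law is invariant and ergodic
under $\Z^2$, and
$$L=1+\psum_e\E|\log\nu(e)|<\infty.$$
The {\bf Kasteleyn matrix} has entries $K(e)=\pm\nu(e)$, with fixed periodic
signs whose product around a face of degree $2k$ is $(-1)^{k+1}$.

\subsection{Free energy}\label{free}

A {\bf configuration} in $\Lambda_n$ is a matching whose black vertices are
those of $\Lambda_n$ and which covers every white vertex having all its
neighbors in $\Lambda_n$. Its {\bf flux} is the sum of $w-b$ over its dimers
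$bw$. For $B\in\R^2$ give the dimer $bw$ the weight $\nu(bw)e^{B\cdot(w-b)}$,
and let $Z_n(B)$ be the total weight of the configurations. By the subadditive
ergodic theorem \cite{AK}, $n^{-2}\log Z_n(B)$ converges almost surely to a
deterministic convex function $F(B)$, the {\bf free energy}. It is not affected
by changing the conventions in a boundary layer of bounded width.

The {\bf Newton polygon} $N$ is the set of vectors $\sum'\omega(bw)(w-b)$, where
$\omega\ge0$ is periodic and sums to $1$ at each vertex. It has non-empty
interior, since small circulations can be added to the function in (a).
Averaging over translations shows that fluxes lie within $o(n^2)$ of $n^2N$,
and periodic matchings attain the corners of $N$. Hence
$$|F(B)-\max_{s\in N}B\cdot s|\le CL .$$
So the Legendre transform $\sigma$ of $F$ has domain $N$. Put
$$\Delta(s)=\partial\sigma(s)=\{B:s\in\partial F(B)\}.$$
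For $s$ interior to $N$ this is a non-empty compact convex set, bounded in terms
of $L$ and the distance from $s$ to $\partial N$. For $s\in\partial N$ it is
empty, or its recession cone is the outward normal cone of $N$ at $s$.
We call $B$ {\bf extreme} if $F$ is not affine on any segment of positive length
with midpoint $B$. For $B\in\Delta(s)$ this means that $B$ is an extreme point
of $\Delta(s)$.

Weights of period $m$, translated by a uniform element of $(\Z/m\Z)^2$, are a
special case. We use two facts about them from \cite[Section 3]{KOS}; see
\cite{Sh} for the equality of the free energies defined on boxes and on tori.
\begin{enumerate}
\item[(P1)] $\sigma$ is strictly convex in the interior of $N$.
\item[(P2)] If $F$ is not affine near $B$, there is a non-zero complex function
$\phi$ on white vertices with $K\phi=0$ and $\phi(w+x)=\chi(x)\phi(w)$ for
$x\in m\Z^2$, where $\chi$ is a character with $|\chi(x)|=e^{B\cdot x}$.
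\end{enumerate}
We call $\phi$ a {\bf Bloch function}. The characters that occur form a complex
curve, in which the non-real ones are dense.

\subsection{Stationary discrete analytic functions}

A real function $f$ on white vertices is {\bf discrete analytic} if
$\sum_wK(bw)f(w)=0$ for every $b$. A {\bf stationary function} is a random
non-zero discrete analytic function, possibly involving more randomness than
$\nu$, such that the joint law of $\nu$ and the line $\R f$ is invariant under
$\Z^2$. Put
$$u(w)=\log|f(w)|,\qquad U(b)=\max_{w\sim b}u(w).$$
We will see that $U$ is finite. We say that $f$ has {\bf growth vector} $B$ if
$$\frac{U(b+x)-U(b)-B\cdot x}{|x|}\to0\quad\mbox{in probability as }x\to\infty.$$
For example, if $\phi$ is as in (P2) and $\theta$ is uniform, then
$\Re(e^{i\theta}\phi)$ is stationary with growth vector $B$. The almost periodic
functions of \cite{KS} are the case $B=0$.

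\begin{thm}\label{main}
The free energy $F$ is continuously differentiable. Let $B\in\R^2$ and
$s=\nabla F(B)$.
\begin{enumerate}
\item A stationary function with growth vector $B$ exists if and only if $B$ is
extreme.
\item If $B$ is extreme, there is a vector space $E_B(\nu)$ of dimension one or
two, depending measurably and equivariantly on $\nu$, which almost surely
contains any given such function. Its dimension is one unless $\Delta(s)=\{B\}$.
\item Each such function defines a Markov chain on the faces of $G$ whose wired
spanning forests are in measure-preserving bijection with marked dimer
configurations (Theorem \ref{bijection}). In a box of side $n$ all these
configurations have flux $n^2s+o(n^2)$.
\item If $B$ is extreme and $s$ is interior to $N$, then for some such function
the chain is carried by a T-graph with non-overlapping convex tiles, which is
stationary up to affine maps (Theorem \ref{tiling}).
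\end{enumerate}
\end{thm}

Both dimensions occur already for periodic weights. We do not determine which
one occurs when $\Delta(s)=\{B\}$. Nor do we claim that the tiling is unique or
that it fills the whole plane.

An {\bf ergodic function} is a stationary function that has a growth vector and
is ergodic jointly with $\nu$. Several ergodic functions will always be taken
jointly ergodic. Such a coupling exists: make them conditionally independent
given $\nu$ and pass to an ergodic component.

We use the ergodic theorem in the following form. If $r$ has stationary ergodic
integrable increments, with mean gradient $\beta$, then $r(x)-r(0)-\beta\cdot x$
is $o(|x|)$ in $L^1$. Its largest absolute value within bounded distance of
$\partial\Lambda_n$ is $o(n)$ in probability. If the increments are bounded, the
same holds over all $|x|\le n$.

\section{Markov chains and their spanning forests}\label{chains}

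In this section we show that the signs of a stationary function have the
pattern found in a T-graph. This gives a Markov chain, and we compute the flux
of the corresponding dimer configurations.

\subsection{Straight corners}

We first make the black vertices trivalent. Replace a black vertex of degree at
least four by two, one keeping two consecutive edges and the other the rest.
Join them to a new white vertex by edges with $K=1$ and $K=-1$, give all three
the old position, and repeat periodically. The faces, dimer coverings and
discrete analytic functions are unchanged, and (a) and the sign condition
persist. So does (b) for black sets: a set containing both new vertices gains
one vertex and one neighbor, and in a set containing only one, that vertex has
a neighbor shared with no other. We do not use (b) for white sets before
Section \ref{tilings}. By Euler's formula a period now contains equally many
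black vertices, white vertices and faces.

A {\bf corner} $c=(e,e')$ is a pair of edges at a black vertex, with $e'$
following $e$ counterclockwise. It lies in a face, and we regard it as an arrow
from the white end $w$ of $e$ to the white end $w'$ of $e'$. Given signs
$\epsilon(w)=\pm1$, call $c$ {\bf straight} if $K(e)\epsilon(w)$ and
$K(e')\epsilon(w')$ have the same sign. By the sign condition, each face has an
odd number $1+2\,\ind(v)$ of straight corners. We think of $\ind(v)\ge0$ as a
number of zeros.

Call $\epsilon$ {\bf admissible} if each black vertex has one straight corner
rather than three. The two edges of that corner are {\bf short}, and the third
is {\bf long}. A {\bf signing} of a discrete analytic $f$ is an admissible
$\epsilon$ with $\epsilon f\ge0$. Put $x_e=K(e)f(w)$. At a black vertex with
long edge $e_0$ and short edges $e_1,e_2$ we then have
$|x_{e_0}|=|x_{e_1}|+|x_{e_2}|$. With $\rho_b=1+\sum_{e\ni b}|\log\nu(e)|$, it
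follows that
\begin{equation}\label{two}
u\ge U(b)-\rho_b\quad\mbox{at the white ends of $e_0$ and of at least one of $e_1,e_2$.}
\end{equation}

Every $f$ has a signing. Only the black vertices with three vanishing neighbors
impose a constraint, and by compactness we need only treat a finite set $S$ of
them. By (b) and Hall's theorem, $S$ can be matched into its neighbors avoiding
any prescribed one. So a generic matrix with the sign pattern of the rows $S$
of $K$ has a nowhere zero null vector, whose signs we use.

The next lemma bounds the perimeter of a set on which $f$ is small. Related
counts of sign changes are used for harmonic functions in \cite{BCG}.

\begin{lem}\label{holes}
Let $\epsilon$ be admissible, let $H$ be a finite set of white vertices, and let
$S$ be the set of black vertices with three neighbors in $H$. Call a black
vertex exceptional if it has exactly two edges to $H$, or exactly one which is
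long. Then the number of edges joining a neighbor of $S$ to a black vertex
outside $S$ is at most
$$C\Big(\#\{\mbox{exceptional vertices}\}+\sum_{v\ {\rm touching}\ H}\ind(v)\Big).$$
\end{lem}

\begin{proof}
Consider a component of the graph induced on $S$ and its neighbors. Say it has
$a$ black and $a+k$ white vertices, and $m$ edges leave it, of which $m'$ go to
exceptional vertices. Then $k\ge2$ by (b), and $k\ge m\min\omega$ by (a). The
component has $a-k+1$ bounded faces, so at most $a-k+1+m$ faces of $G$ touch it.
These faces contain the straight corners of its $a$ black vertices and of the
$m-m'$ distinct non-exceptional vertices adjacent to it. Hence
$2\sum\ind(v)\ge k-1-m'\ge k/2-m'$, the sum being over these faces. Now add over
the components; each face touches boundedly many.
\end{proof}

\subsection{Regularity}

Call $f$ {\bf regular} if $U$ is finite and every signing has $\ind(v)=0$ for
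all $v$. A regular function may vanish at some white vertices.

\begin{lem}\label{regular}
A stationary function is almost surely regular. If it has growth vector $B$,
then $\E|U(b)-U(b')|\le C(L+|B|)$ whenever $b,b'$ have a common neighbor.
\end{lem}

\begin{proof}
For any signing, $\sum_{v\in\Lambda_n}\ind(v)=O(n)$, because black vertices and
faces have the same density. Apply Lemma \ref{holes} to the zeros of $f$ in
$\Lambda_n$. Exceptional vertices occur only near $\partial\Lambda_n$. So only
$O(n)$ pairs $b,b'$ in $\Lambda_n$ with a common neighbor have
$U(b)=-\infty<U(b')$. By stationarity there are none. As $f\ne0$, $U$ is finite.
In particular, splitting the black vertices did not change the growth vector.

Choose the signs at the zeros of $f$ by independent fair coins. The expected
number of straight corners per period equals the number of faces, and each face
has at least one. So each has exactly one, for every outcome of the coins on
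that face. This proves regularity.

Now normalize $U(b_0)=0$ at some $b_0$, and apply Lemma \ref{holes} to
$H=\{w\in\Lambda_n:u(w)\le t\}$. By (\ref{two}), a vertex $b$ away from
$\partial\Lambda_n$ can be exceptional only if $U(b)-\rho_b\le t<U(b)$.
Integrating over $t\in I=[-(2|B|+1)n,(2|B|+1)n]$ gives
$$\sum_{b,b'}|U(b)-U(b')|\,1_{\{U(b),U(b')\in I\}}
\le C(1+|B|)n^2+C\sum_{b\in\Lambda_n}\rho_b ,$$
with the first sum over pairs in $\Lambda_n$ having a common neighbor. The
indicators tend to $1$ in probability, uniformly in the pair. Take expectations
and divide by $n^2$.
\end{proof}

Thus $B$ is the mean gradient of $U$, and almost every ergodic component of $f$
also has growth vector $B$.

As in the theory of t-holomorphic functions \cite{CLR}, we attach complex values
to $f$. Since the three numbers $x_e$ at a black vertex sum to zero, there are
unique $Z_e\in\C$ with $\Re Z_e=x_e$ and $Z_{e'}=e^{2\pi i/3}Z_e$ at each corner.
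Put $z_e=z_e(f)=Z_e/K(e)$. Then
$$\Re z_e=f(w),\qquad \big|\log|z_e|-U(b)\big|\le C\rho_b\qquad(e=bw).$$
For regular $f$ with a signing, let $\alpha_e\in[-\pi/2,\pi/2]$ be the argument
of $\epsilon(w)z_e$, and let $J_c$ be the indicator that $c$ is straight.
Comparing arguments gives
\begin{equation}\label{phase}
\alpha_{e'}-\alpha_e=\pi(J_c-\tfrac13),\qquad c=(e,e').
\end{equation}

\begin{lem}\label{white}
Let $f$ be regular and $w$ white. If $|\alpha_e|>\pi/6$ for all $e\ni w$, these
angles all have the same sign. In every case, the convex hull of the $z_e$,
$e\ni w$, is at distance at least $\frac12\min_{e\ni w}|z_e|$ from $0$.
\end{lem}

\begin{proof}
By (\ref{phase}), the corner beginning with $e$ is straight if
$\alpha_e<-\pi/6$, and the corner ending with $e$ is straight if
$\alpha_e>\pi/6$. Suppose that all $|\alpha_e|>\pi/6$ and both signs occur. Then
both kinds of sign change occur around $w$, and one kind puts two straight
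corners in a face. This proves the first claim. For the second, either the
$z_e$ lie in a sector of angle $\pi/3$, or $|f(w)|\ge|z_e|\cos(\pi/6)$ for some $e$.
\end{proof}

A {\bf fractional marking} is a function $J\ge0$ on corners which sums to $1$ at
each black vertex and each face. It is a {\bf marking} if its values are $0$ and
$1$. A marking is a bijection $b\leftrightarrow v(b)$, and it determines long and
short edges as before. A signing of a regular function gives a marking. For
stationary $J$ put
$$\tau(J)=\psum_c\E J_c\,(b_c-v_c),$$
where $b_c$ and $v_c$ are the vertex and the face of $c$.

The difference $J-J'$ of two fractional markings is a divergence-free flow from
faces to black vertices, and the arrows $w\to w'$ form the dual graph. So there
is a {\bf height function} $k$ on white vertices, whose increments and mean
gradient are
\begin{equation}\label{height}
k(w')-k(w)=J'_c-J_c,\qquad \E\nabla k=i\big(\tau(J)-\tau(J')\big).
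\end{equation}
If $J,J'$ come from two signings of one regular function, we can take
$k(w)=(\alpha'_e-\alpha_e)/\pi$. This is independent of $e\ni w$ by Lemma
\ref{white}, and it is bounded. Hence $\tau$ depends only on $f$. Unless stated
otherwise we sign the zeros by fair coins.

\subsection{From dimers to trees}

A regular function with a signing defines a Markov chain on faces. From $v(b)$
the chain crosses one of the short edges $e_1,e_2$ of $b$, and it crosses $e_1$
with probability
$$\frac{|x_{e_2}|}{|x_{e_1}|+|x_{e_2}|}.$$
This is the martingale step of \cite{KS} on a segment divided into parts of
lengths $|x_{e_1}|$ and $|x_{e_2}|$. When black vertices have been split, the
segments overlap as in \cite[Section 4.3]{KS}.

Let $X$ be a union of faces forming a closed disk, and fix a black root vertex
on its boundary. A {\bf wired forest} chooses a transition from each face of $X$
without forming a cycle. Its probability is proportional to the product of the
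transition probabilities. If $f$ has zeros, we set $|f(w)|=\delta$ there and let
$\delta\to0$. The forest measure converges, being rational in $\delta$.

A {\bf marked dimer configuration} assigns the edges of $X$ bijectively to the
faces and non-root vertices of $X$, so that each vertex receives an incident
edge and each face $v(b)$ receives a short edge of $b$. The edges assigned to
white vertices are the {\bf dimers}. The three edges at a black vertex $b$
interior to $X$ go to $b$, to $v(b)$, and to a white vertex. So $b$ lies in
exactly one dimer. If that dimer is long there are two ways to assign the other
two edges, and this choice is the mark.

The next theorem is the form of \cite[Theorem 3.4]{KS} that we need. The
bijection uses only the marking.

\begin{thm}\label{bijection}
The edges assigned to faces give a bijection from marked dimer configurations
to wired forests. Under the forest measure, given the assignment at the black
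vertices of $\partial X$, the other dimers form a perfect matching of the
remaining vertices with probability proportional to $\prod\nu(e)$.
\end{thm}

\begin{proof}
Suppose only that the faces and the interior vertices of $X$ have been assigned
distinct edges by the rules above. We claim that the transitions form no cycle.
A cycle would enclose a non-empty set of interior vertices. These vertices,
with the edges and faces they span, form a complex without holes, so its Euler
characteristic is positive. But each vertex and face of this complex is
assigned a different edge of the complex, a contradiction.

Conversely, by planar duality the edges not crossed by a wired forest form a
spanning tree of $X$. The only way to assign them to the non-root vertices is to
give each vertex its edge towards the root.

For an interior $b$, the probabilities of the transitions from $v(b)$ compatible
with a dimer $e\ni b$ sum to $|x_e|/|x_{e_0}|$. These weights are gauge
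equivalent to $\nu$. If $f$ has zeros, the weights for $\delta>0$ are gauge
equivalent to weights that tend to $\nu$.
\end{proof}

\subsection{The slope of the chain}

Sum the positions of the black ends of all edges of $X$, sorted by what they are
assigned to. This shows that every marked dimer configuration has flux
\begin{equation}\label{flux}
c(X)+\sum_{b:\,v(b)\in X}(b-v(b)).
\end{equation}
Here $c(X)$ is the sum of the positions of the faces and non-root vertices of
$X$, less the sum over edges of the position of the black end.

Fix disks $X_n$ which agree with $\Lambda_n$ outside a boundary layer of bounded
width. The terms of $c(X_n)$ from one period have total coefficient zero, so
$c(X_n)=O(n^2)$. Fix a subsequence along which $c(X_n)/n^2$ tends to some
$\kappa$, and restrict $n$ to it for now. Define the {\bf slope} of $J$, or of
$f$, to be $\kappa+\tau(J)$. For an ergodic marking of slope $s$, the flux
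(\ref{flux}) is $n^2s+o(n^2)$.

Any perfect matching of $G$ gives a wired forest, by the claim in the last
proof. So the slope of a periodic marking is a limit of normalized fluxes, and
lies in $N$. By Birkhoff's theorem the same holds for periodic fractional
markings.

\begin{thm}\label{slope}
If an ergodic function has growth vector $B$ and slope $s$, then $B\in\Delta(s)$.
\end{thm}

\begin{proof}
Take a configuration $M$ in a box slightly larger than $X=X_n$, and mark its
long dimers. For a long dimer $bw$, let $e$ be the short edge that is not
crossed, and replace $\nu(bw)$ by $|x_e|/|f(w)|$. The two marks together have
weight $\nu(bw)$. Discard the marks of weight zero. By the claim in the proof of
Theorem \ref{bijection}, $M$ determines a wired forest on $X$, hence a marked
dimer configuration $M'$.

Let $T$ consist of the white vertices of $X$ and the uncrossed edges at interior
black vertices. It is a forest in which black vertices have degree two. Both $M$
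and $M'$ match these black vertices within $T$. Each therefore leaves over one
white vertex in each component of $T$, and that vertex is near $\partial X$.
In each component containing a black vertex, choose a black neighbor $b$ of the
vertex left over by $M'$. Rematch the component so as to leave over the white
end of the long edge of $b$. The resulting matching $M''$ of $T$ differs from
$M'$ in $O(n)$ dimers, so it has flux $n^2s+o(n^2)$, uniformly in $M$.

Suppose that $M$ leaves over $w$ and $M''$ leaves over $w''$ in such a component.
The two matchings differ along the path from $w$ to $w''$. On this path $f\ne0$,
because $M$ has positive weight. The ratio of the weight of $M''$ to that of $M$
in the component telescopes to
$$\frac{|f(w'')|e^{-B\cdot w''}}{|f(w)|e^{-B\cdot w}}.$$
By (\ref{two}), the logarithm of the product of these ratios is at least
$$-C\sum_{b\ {\rm near}\ \partial X}\big(|U(b)-B\cdot b|+\rho_b+|B|\big).$$
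With the normalization $U(b_0)=0$, this is $o(n^2)$ in probability.

The map $M\mapsto M''$ is at most $e^{O(n)}$-to-one, and the dimers in the
boundary layer contribute a factor $e^{O(n)}$ in probability. Restricting $M''$
to a slightly smaller box, we find for every $B'$ that
$F(B')\ge F(B)+(B'-B)\cdot s$.
\end{proof}

\section{Comparing stationary functions}\label{pairs}

In this section we count the zeros of linear combinations of ergodic functions
$f_1,f_2,\ldots$. We denote their growth vectors by $B_j$ and their slopes by $s_j$.

\subsection{A summation formula}

Let $J,J'$ be fractional markings and $r$ a real function on white vertices. Let
$r_c^-\le r_c^+$ be its values at the two ends of the corner $c$. For a face or
black vertex $y$ put
$$I_y=\sum_{c\ {\rm at}\ y}\Big(\frac{r_c^+-r_c^-}2+J_cr_c^--J'_cr_c^+\Big).$$
This does not change when a constant is added to $r$. Also $I_y\ge0$, since half
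the variation of $r$ around $y$ is at least its oscillation there.

Suppose that $J,J'$ come from signs $\epsilon,\epsilon'$. Use the signs $\epsilon$
on $\{r>t\}$ and $\pm\epsilon'$ on $\{r<t\}$, and let $n_y^\pm(t)$ be the
resulting number of straight corners at $y$. Integrating corner by corner gives
\begin{equation}\label{glue}
I_y=\int\Big(\frac{n_y^+(t)+n_y^-(t)}2-1\Big)\,dt.
\end{equation}

\begin{lem}\label{sum}
If $J$, $J'$ and the increments of $r$ are jointly stationary and ergodic, and
the increments are integrable with mean gradient $\beta$, then
$$\psum_v\E I_v-\psum_b\E I_b=\beta\cdot\big(\tau(J)-\tau(J')\big).$$
\end{lem}

\begin{proof}
Define $r(y)$ to be the value of $r$ at a periodically chosen white vertex
adjacent to $y$, and subtract it from $r$ in $I_y$. Each corner occurs in one
$I_v$ and one $I_b$, so the left side equals
$$\psum_c\E\big[(J_c-J'_c)(r(b_c)-r(v_c))\big].$$
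The linear part of $r$ gives the right side. Sum the contribution of the
remainder over $\Lambda_n$. Since $J-J'$ is bounded and divergence free, only
$O(n)$ boundary terms survive, each $o(n)$ in $L^1$. So this contribution has
mean zero.
\end{proof}

\subsection{Two functions}

Put $A_{12}(b)=\Im\big(\overline{Z_e(f_1)}Z_e(f_2)\big)$, which is the same for
the three edges $e$ at $b$. Up to a constant factor it is the signed area of the
triangle with sides $K(bw)(f_1+if_2)(w)$. For a corner $(e,e')$ at $b$ on whose
ends $f_1\ne0$, a direct calculation gives
\begin{equation}\label{ratio}
\frac{f_2(w')}{f_1(w')}-\frac{f_2(w)}{f_1(w)}
=-\frac{\sqrt3}2\,\frac{A_{12}(b)}{x_e(f_1)\,x_{e'}(f_1)}.
\end{equation}
Call $f_1,f_2$ an {\bf oriented pair} if $A_{12}$ has a constant sign
$\eta_{12}=\pm1$, and the angles of the triangles at the corners of each face add
up to $\pi$. The direction of $f_1+if_2$ modulo $\pi$ then turns monotonically
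through $\pi$ around a face. So its values on a face are pairwise non-parallel.

\begin{lem}\label{pair}
For two ergodic functions, $(B_1-B_2)\cdot(s_1-s_2)\ge0$. If equality holds,
then $s_1=s_2$, and the functions are proportional or form an oriented pair.
\end{lem}

\begin{proof}
Let $J,J'$ be the markings of $f_1,f_2$, and let $r=\log|f_1/f_2|$, with the value
$+\infty$ at common zeros. At a black vertex, $|x_e(f_1)|$ on the long edge of
$f_1$ is the sum of the other two values, while $|x_e(f_2)|$ is at most the sum
of the other two. So the minimum of $r$ over the three neighbors is attained on
the straight corner of $f_1$. Likewise the maximum is attained on that of $f_2$.
For finite $r$ this says that $I_b=0$.

We truncate $r$ so as to keep this property. By (\ref{two}), the median $m(b)$ of
$r$ over the neighbors of $b$ is within $\rho_b$ of $U_1(b)-U_2(b)$. Let $r_M(w)$
be the point nearest to $r(w)$ in
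$$\big[\min_{b\sim w}m(b)-M,\ \max_{b\sim w}m(b)+M\big].$$
This preserves the weak order of the three values at each black vertex, so
$I_b=0$ for $r_M$. Moreover $r_M$ has integrable increments and mean gradient
$B_1-B_2$. Lemma \ref{sum} gives the inequality.

Suppose that equality holds. Then $I_v=0$ for all $v$ and $M$. Let $M\to\infty$
in (\ref{glue}). For almost every $t$ the signs used there are signings of
$f_1\pm e^tf_2$, with fair coins at the zeros. Hence $f_1-\lambda f_2$ is regular
for almost every $\lambda$.

Let $S_\lambda$ be the set of black vertices at all of whose neighbors
$f_1-\lambda f_2$ vanishes. These sets are disjoint, and their union is
$\{A_{12}=0\}$. Apply Lemma \ref{holes} to the neighbors of $S_\lambda$ in
$\Lambda_n$, using a signing of a regular $f_1-\lambda'f_2$ with $\lambda'$ very
close to $\lambda$. All indices vanish, and the exceptional vertices are
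elements of $S_\lambda$ near $\partial\Lambda_n$. Summing over $\lambda$, we see
that only $O(n)$ pairs $b,b'$ in $\Lambda_n$ with a common neighbor have
$b\in S_\lambda$ and $b'\notin S_\lambda$ for some $\lambda$. By stationarity
there are none. So either the functions are proportional or $A_{12}$ is nowhere
zero.

In the second case fix $w$, and let $h$ be a non-zero combination of $f_1,f_2$
with $h(w)=0$. The numbers $z_e(h)$, $e\ni w$, are imaginary and non-zero.
Lemma \ref{white}, applied to regular combinations close to $h$, shows that
their imaginary parts have one sign. So $A_{12}$ has one sign around $w$, and
therefore everywhere. The angle of a triangle at the corner $c$ is the measure
of the set of $\theta\in[0,\pi)$ for which $c$ is straight for
$f_1\cos\theta+f_2\sin\theta$. By regularity the angles in each face add up to
$\pi$, and the pair is oriented.

In both cases $z_e(f_1)/z_e(f_2)$ has an argument $\theta(b)$ which is constant,
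or stays in one of $(0,\pi)$ and $(-\pi,0)$. The integer
$$k=\big(\theta(b)-\alpha_e(f_1)+\alpha_e(f_2)\big)/\pi$$
is the same for all edges $e=bw$ at $w$. Indeed, by Lemma \ref{white} it varies
continuously when the values $z_e$ on two such edges are interpolated linearly.
By (\ref{phase}) it is a height function for $J-J'$. It is bounded, so $s_1=s_2$.
\end{proof}

\subsection{Three functions}

Write $[B_1,B_2,B_3]=\det(B_2-B_1,B_3-B_1)$.

\begin{lem}\label{triple}
If three linearly independent ergodic functions have the same slope, then
$$\eta_{12}\eta_{23}\eta_{31}\,[B_1,B_2,B_3]>0.$$
\end{lem}

\begin{proof}
The three pairs are oriented by Lemma \ref{pair}. After changing signs and
relabeling we may assume $\eta_{12}=\eta_{23}=\eta_{31}=1$. We will map the plane
to the coefficients of the combination that vanishes at a given place, and
compute the area of the image in two ways.

Form a planar graph $\Gamma$ on the black vertices, with an edge $bb'$ for each
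two consecutive edges $bw,b'w$ at a white vertex. Its faces correspond to the
faces and the white vertices of $G$. Along $bb'$ let $z_j$ interpolate linearly
from $z_{bw}(f_j)$ to $z_{b'w}(f_j)$. The ratios of the $z_j$ are continuous on
$\Gamma$. Their real parts are constant along $bb'$, so $\Im(\bar z_jz_l)$ is
linear there and keeps the sign $\eta_{jl}$. Hence the equation
$$\Phi_1z_1+\Phi_2z_2+z_3=0$$
defines a continuous map $\Phi:\Gamma\to(0,\infty)^2$. It takes $bb'$
monotonically to a segment of the line
$$\ell_w=\{p:\ p_1f_1(w)+p_2f_2(w)+f_3(w)=0\}.$$

Let $p$ lie on none of these lines, and put $h=p_1f_1+p_2f_2+f_3$. Summing
(\ref{phase}) around a face $v$, for $h$ and for $f_1$, shows that the winding
number of $z(h)/z_1$ along the counterclockwise cycle $\partial v$ is the index
of $h$ at $v$. On the other hand
$$z(h)/z_1=(p_1-\Phi_1)+(p_2-\Phi_2)\,z_2/z_1,\qquad\Im(z_2/z_1)>0.$$
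Deforming $z_2/z_1$ to $i$, we get $\wind(\Phi(\partial v),p)\ge0$.

Let $\Psi=(\log\Phi_1,\log\Phi_2)$ and
$a(v)=\int\wind(\Psi(\partial v),p)\,dp\ge0$. Rescaling the $f_j$ translates
$\Psi$, so $a$ is stationary. The sides of $\Phi(\partial v)$ lie on pairwise
non-parallel lines and cannot cancel. So $a(v)=0$ only if $\Phi$ is constant on
$\partial v$. The functions are independent, so $\Phi$ is not constant, and
$\sum'\E a(v)>0$. It remains to prove
\begin{equation}\label{area}
\psum_v\E a(v)\le[B_1,B_2,B_3].
\end{equation}

We do not know that $\Psi$ has integrable increments. We therefore compare it
with $\Psi_0=(U_3-U_1,U_3-U_2)$, extended linearly along edges. For an edge $bb'$
let $\gamma$ be the loop which follows $\Psi$ from $b$ to $b'$ and returns by
straight segments through $\Psi_0(b')$ and $\Psi_0(b)$. It consists of four arcs
monotone in each coordinate, so its winding numbers are bounded.

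The numbers $\Phi_1|z_1|,\Phi_2|z_2|,|z_3|$ are the sides of a triangle, so the
two largest are within a factor $2$. By Lemmas \ref{regular} and \ref{white},
$\log|z_j|-U_j(b)$ is bounded along $bb'$ by an integrable random variable. It
follows that, for an integrable $W$, the loop $\gamma-\Psi_0(b)$ lies within
distance $W$ of the three rays on which $\max(t_1,t_2,0)$ is attained twice.
This neighborhood is star-shaped about $0$. If $D<\infty$ is the diameter of
$\gamma$, dominated convergence gives
\begin{equation}\label{loop}
\E\int_{|p-\Psi_0(b)|\le R}|\wind(\gamma,p)|\,dp\le C\,\E[W\min(D,R)]=o(R).
\end{equation}

Let $\Gamma_n$ be the sum of the boundaries of the faces of $\Gamma$ in
$\Lambda_n$. It has $O(n)$ edges. Let $Q_n$ be a square about $\Psi_0(b_0)$ whose
side is a large constant times $n$. With probability tending to one it contains
$\Psi_0(\Gamma_n)$. On $\Gamma_n$ the map $\Psi_0$ has variation $O(n)$ and is
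within $o(n)$ of an affine map, whose gradient has rows $B_3-B_1$ and $B_3-B_2$.
By summation by parts, the signed area of $\Psi_0(\Gamma_n)$ is
$n^2[B_1,B_2,B_3]+o(n^2)$. The white faces of $\Gamma$ enclose no area under
$\Psi$. So (\ref{loop}) gives, in probability,
$$\sum_{v\in\Lambda_n}\int_{Q_n}\wind(\Psi(\partial v),p)\,dp
=n^2[B_1,B_2,B_3]+o(n^2).$$
Each term is non-negative, and equals $a(v)$ with probability tending to one
uniformly in $v$. This proves (\ref{area}).
\end{proof}

Functions with distinct growth vectors are linearly independent, since one of
them dominates the others far away in a generic direction. For the same reason,
a combination of functions with growth vector $B$ cannot have a different growth
vector.

\section{Construction and classification}\label{construct}

In this section we construct stationary functions as limits of Bloch functions,
and prove all of Theorem \ref{main} except its last part. The difficulty is that
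a limit need not be ergodic, and its mean growth need not be the limit of the
growth vectors.

\subsection{Limits}

\begin{lem}\label{limit}
Let $\nu_k$ be ergodic weights converging in law to $\nu$, with $\log\nu_k$
uniformly integrable. Let $f_k$ be ergodic functions for $\nu_k$, with growth
vectors $B_k\to B$ and slopes $s_k\to s$. Then a subsequence converges in law to
a stationary function $f$ for $\nu$. Almost every ergodic component of $f$ has
slope $s$ and a growth vector $\hat B\in\Delta(s)$. Moreover $\hat B$ is
integrable, and
$$(B-\E\hat B)\cdot(s-s')\ge0$$
whenever $s'$ is the slope of a periodic fractional marking.
\end{lem}

\begin{proof}
Normalize $U_k(b_0)=0$. By Lemma \ref{regular} the $f_k$ are tight, and any limit
$f$ is a stationary function for which $U$ has integrable increments. Take the
limit jointly with the signings, and let $J$ be the limiting marking. Let
$\hat B,\hat s$ be the growth vector and slope of the ergodic component. Then
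$\E\hat s=s$.

Let $J'$ be a periodic fractional marking of slope $s'$. We apply Lemma \ref{sum}
with
$$r(w)=\min_{b\sim w}U(b).$$
For $w\sim b$ we have $u(w)\le r(w)\le U(b)$. By (\ref{two}), every $r_c^+$ at $b$
is within $\rho_b$ of the maximum of $r$ around $b$. For the same reason, $r_c^-$
on the straight corner is within $\rho_b$ of the minimum. Around a black vertex
half the variation equals the oscillation, so $0\le I_b\le2\rho_b$.

Thus the $I_b$ are uniformly integrable along the sequence, while the $I_v$ are
non-negative. All are continuous local functions of $U$ and the marking.
Fatou's lemma gives
\begin{equation}\label{fatou}
\E\big[\hat B\cdot(\hat s-s')\big]\le B\cdot(s-s').
\end{equation}
Choose $J'=\E J$, so that $s'=s$. For two independently chosen components this
gives $\E[(\hat B_1-\hat B_2)\cdot(\hat s_1-\hat s_2)]\le0$. By Lemma \ref{pair},
$\hat s_1=\hat s_2$ almost surely, so $\hat s=s$. Theorem \ref{slope} and
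(\ref{fatou}) give the remaining claims.
\end{proof}

\subsection{Existence}

\begin{lem}\label{allslopes}
If $\Delta(s)\ne\emptyset$, some ergodic function has slope $s$. The free energy
is continuously differentiable.
\end{lem}

\begin{proof}
First let $s$ be interior to $N$. Fix a typical sample of $\nu$. Let $\nu_m$ be
the periodic extension of its restriction to $\Lambda_m$, translated at random.
By the ergodic theorem $\nu_m\to\nu$ in law, with $\log\nu_m$ uniformly
integrable. Let $B_m$ be an extreme point of the set $\Delta(s)$ for $\nu_m$.
These points are bounded. By (P2) there is an ergodic function for $\nu_m$ with
growth vector $B_m$. By Theorem \ref{slope} and (P1) its slope is $s$. Now apply
Lemma \ref{limit}.

If $s\in\partial N$ and $\Delta(s)\ne\emptyset$, there are interior points
$s_k\to s$ at which $\sigma$ is differentiable and $\nabla\sigma(s_k)$ converges
\cite[Theorem 25.6]{Rock}. An ergodic function of slope $s_k$ has growth vector
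$\nabla\sigma(s_k)$, so Lemma \ref{limit} applies again.

Suppose that $\partial F(B)$ contains a segment. Then $\sigma$ is affine on it.
Take distinct points $s_1,s_2$ inside the segment, and ergodic functions with
these slopes. Both $B_1\cdot(s_1-s_2)$ and $B_2\cdot(s_1-s_2)$ equal
$\sigma(s_1)-\sigma(s_2)$, contrary to Lemma \ref{pair}. So the convex function
$F$ is differentiable, hence continuously differentiable.
\end{proof}

An ergodic function with growth vector $B$ therefore has slope $\nabla F(B)$.
This determines $\kappa$, so $c(X_n)/n^2$ converges along the full sequence, and
part 3 of Theorem \ref{main} is proved. By taking expectations of markings we
also see that the slopes of periodic fractional markings fill all of $N$.

\begin{lem}\label{exist}
Every extreme $B$ is the growth vector of an ergodic function.
\end{lem}

\begin{proof}
Every extreme point of a closed convex set is a limit of exposed points
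\cite[Theorem 18.6]{Rock}. Applied to the epigraph of $F$, this gives $B_k\to B$
with $\Delta(s_k)=\{B_k\}$, where $s_k=\nabla F(B_k)\to s=\nabla F(B)$. Apply
Lemma \ref{limit} to ergodic functions of slopes $s_k$. The vector
$\xi=B-\E\hat B$ lies in the normal cone of $N$ at $s$. So $B-\xi=\E\hat B$ and
$B+\xi$ both lie in $\Delta(s)$. Since $B$ is extreme, $\xi=0$, and then
$\hat B=B$ almost surely.
\end{proof}

\subsection{Slopes on the boundary}

When $s\in\partial N$ the set $\Delta(s)$ is unbounded, and need not be the
convex hull of its extreme points. For this case we need one more lemma.

\begin{lem}\label{boundary}
Let $s\in\partial N$, let $\xi\ne0$ be in the outward normal cone at $s$, and turn
the plane so that $\xi$ points up. Non-proportional ergodic functions of slope
$s$ have growth vectors with different horizontal coordinates. Any three such
vectors, numbered from left to right, satisfy $[B_1,B_2,B_3]>0$.
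\end{lem}

\begin{proof}
Take two or three such functions $f_j$, pairwise non-proportional. Let $\bar J$ be
the average of their expected markings, and call a corner frozen if
$\bar J_c=0$. Since zeros are signed by coins, $x_e(f_j)x_{e'}(f_j)<0$ almost
surely at a frozen corner. A frozen cycle is a directed cycle of frozen corners
on the torus. It has a homology class $h\in\Z^2$.

By (\ref{height}), the slope of $\bar J$ can be moved in the direction $d$ exactly
when some $k$ with periodic increments and mean gradient $id$ is non-increasing
along all frozen corners. By the negative cycle criterion for systems of
difference inequalities, this holds exactly when $(id)\cdot h\le0$ for all frozen
cycles. The slopes of periodic fractional markings form $N$. Hence the vectors
$-ih$ generate the normal cone at $s$. This cone contains no line.

Along a lift of a frozen cycle, $f_l/f_j$ has constant sign. By (\ref{ratio}) its
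increments have sign $\eta_{jl}$. So $\log|f_l/f_j|$ is strictly monotone. It
differs from $U_l-U_j$ by a finite stationary quantity, and the ergodic theorem
along $h$ gives
\begin{equation}\label{order}
{\rm sign}\big((B_l-B_j)\cdot h\big)=\eta_{jl}\,{\rm sign}\big(f_j(w)f_l(w)\big)
\end{equation}
for every $w$ on the lift. Lifts of frozen cycles with non-parallel classes have
a white vertex in common. So the left side of (\ref{order}) is the same for all
frozen cycles, and we may replace $h$ by the positive combination $i\xi$, which
points left. This proves the first claim.

Normalize $f_j(w)>0$ at one such $w$. For $B_1,B_2,B_3$ from left to right we get
$\eta_{12}=\eta_{23}=-1$ and $\eta_{31}=1$. Lemma \ref{triple} gives the second claim.
\end{proof}

\subsection{Proof of the classification}

For part 1 of Theorem \ref{main}, it remains to show that the growth vector $B_0$
of an ergodic function $f_0$ is extreme. Suppose not, and let $s$ be its slope.
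By Lemma \ref{exist}, every extreme point of $\Delta(s)$ is the growth vector of
an ergodic function of slope $s$.

Let $s$ be interior to $N$. Then $B_0$ lies inside a segment or a triangle whose
vertices are extreme points of $\Delta(s)$. Lemma \ref{triple} excludes a segment.
For a triangle with counterclockwise vertices $B_1,B_2,B_3$, choose the signs of
the corresponding functions so that $\eta_{0j}=1$. Applying Lemma \ref{triple} to
the triples containing $f_0$ gives $\eta_{12}=\eta_{23}=\eta_{31}=-1$. Then the
three numbers $z_e(f_j)/z_e(f_0)$ lie in the upper half-plane, and their
arguments decrease cyclically. This is impossible.

Let $s\in\partial N$. The set $\Delta(s)$ contains no line. So $B_0$ is a convex
combination of finitely many extreme points, plus a vector $\xi$ of the normal
cone \cite[Theorem 18.5]{Rock}. Apply Lemma \ref{boundary} with this $\xi$, or
with any non-zero normal if $\xi=0$. It puts $B_0$ and those extreme points on the
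graph of a strictly convex function. Then $B_0$ cannot lie on or above a convex
combination of the others, a contradiction.

We turn to part 2. Let $d$ be the largest number of jointly ergodic, linearly
independent functions with growth vector $B$. They have the same slope, so
$d\le2$ by Lemma \ref{triple}. Let $V$ be the span of $d$ such functions. Couple
any stationary function of growth vector $B$ with $V$, conditionally
independently given $\nu$. By the maximality of $d$ it lies in $V$ in almost
every ergodic component. In particular, two conditionally independent copies of
$V$ are equal. So $V$ is a measurable function $E_B(\nu)$ of the weights, and it
is equivariant by stationarity.

Finally suppose that $d=2$. By Lemma \ref{boundary}, $s$ is interior to $N$. If
$\Delta(s)\ne\{B\}$, it has a second extreme point $B'$, and Lemma \ref{triple}
gives $[B,B,B']\ne0$. This is absurd, and part 2 is proved.

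\section{Stationary tilings}\label{tilings}

In this section we draw the Markov chain in the plane. As in \cite{KS}, the
second ingredient is a complex function $g$ on the black vertices of the
original graph with $\sum_bK(bw)g(b)=0$ for all $w$. Given $f$ and $g$, there is a
map $\psi$ from faces to $\C$ which increases by $K(bw)f(w)g(b)$ on crossing $bw$
with $w$ on the left. The faces around $b$ go to a segment parallel to $g(b)$.
The faces around $w$ go to the corners of a {\bf tile}. This is a translate of
$f(w)P_w$, where $P_w$ is the polygon with sides $K(bw)g(b)$.

Extend $g$ by giving it the same value on all parts of a split black vertex. The
two steps of the chain from $v(b)$ then move $\psi$ by $|x_{e_1}|g(b)$ and
$-|x_{e_2}|g(b)$, up to a common sign. So $\psi$ is harmonic for the chain.

\begin{thm}\label{tiling}
Let $B$ be extreme, with $\nabla F(B)$ interior to $N$. Then there are an ergodic
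function $f$ with growth vector $B$ and a function $g$ as above such that the
$P_w$ are strictly convex and the tiles have disjoint interiors. The law of
$(\nu,\R f,g)$ is invariant under $\Z^2$ when $g$ is taken modulo $GL_2(\R)$.
\end{thm}

The tile of $w$ shrinks to a point if $f(w)=0$. This is the kind of degeneration
discussed in \cite[Section 4.4]{KS}. We prove the theorem by following the tilings
through the limits of Section \ref{construct}, after showing that the polygons
$P_w$ cannot collapse.

\subsection{A Harnack inequality}

We state two lemmas for functions on white vertices. They will be applied with
the colors exchanged.

\begin{lem}\label{irreducible}
Let $f$ be an ergodic function with slope interior to $N$. Almost surely, for
every signing, any face can be reached from any other by steps from a face $v(b)$
across a short edge of $b$.
\end{lem}

\begin{proof}
Take a Bloch function $\phi$ with non-real character for constant weights. By
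Lemma \ref{pair} its real and imaginary parts form an oriented pair. So each
corner is straight for $\Re(e^{i\theta}\phi)$ with positive probability. Mixing
its expected marking with one of a suitable slope, we obtain a periodic
fractional marking $J'>0$ with the same slope as $f$. The height function $k$ of
$J-J'$ has bounded increments and mean gradient zero. So almost surely
$\max_{|w|\le n}|k(w)|=o(n)$ along a subsequence. A change of signing changes $k$
by a bounded function.

Suppose that a non-empty proper set $D$ of faces is closed under the steps. Orient
the edges separating $D$ from its complement so that $D$ is on the right. They
contain an infinite directed walk, possibly with repetitions. At a black vertex
of this walk the straight corner is not in $D$, for otherwise all three faces
there would be. So the corners on the right form an infinite directed walk of
non-straight corners. Along it $k$ gains at least $\min J'$ at each step, a
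contradiction.
\end{proof}

The next proof uses the fact that an oriented pair gives an invariant measure for
the chain. The relation between t-embeddings and such measures is the subject of
\cite{BaLR}; see also \cite{CLR}.

\begin{lem}\label{harnack}
Let $f$ be regular and satisfy the conclusion of Lemma \ref{irreducible}. Let
$\nu_k\to\nu$ and $f_k\to f$ pointwise. Let $f_k,f'_k$ be discrete analytic for
$\nu_k$, and suppose that their function $A_k=A_{12}$ is positive. Normalize
$z_e(f'_k)=iz_e(f_k)$ at one fixed edge. Then a subsequence of $f'_k$ converges
pointwise, and $A_{12}>0$ for the limiting pair.
\end{lem}

\begin{proof}
Adding a sufficiently small multiple of $f'_k$ to $f_k$ leaves $A_k$ unchanged, so
we may assume that $f_k$ is nowhere zero. Along a subsequence its signs converge
to a signing of $f$. Put
$$q_c=\frac{A_k(b)}{|x_e(f_k)\,x_{e'}(f_k)|}.$$
Sum (\ref{ratio}) around a given face or black vertex. For large $k$, the value of
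$q$ at the straight corner is the sum of its values at the other corners.

We claim that $A_k(b)=O(A_k(b'))$ whenever $b$ has a corner in $v(b')$. This is
immediate if $f\ne0$ at both ends of the straight corner of $b'$. Otherwise $f$
vanishes at one end $w$. Each neighbor $b_1,\ldots,b_d$ of $w$ has its straight
corner next to $w$, one in each face around $w$, and $f\ne0$ at its other two
neighbors. Compare the two corners next to $w$ in each of these faces. The factor
$f_k(w)$ cancels, and going around $w$ we see that the $A_k(b_j)$ are comparable.
Next add the identities for these $d$ faces, and use the identities at the $b_j$.
The sum of $q$ over the corners of these faces not next to $w$ equals its sum over
the corners of the $b_j$ opposite to $w$. The latter is $O(A_k(b'))$, which proves
the claim.

Since every face can be reached from every other, all the $A_k(b)$ are comparable.
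By the normalization, each stays bounded away from $0$ and $\infty$. If $f(w)\ne0$,
bounds on $f'_k(w)$ and $A_k(b)$ give a bound on $z_{bw}(f'_k)$, and hence on $f'_k$
at all neighbors of $b$. These bounds spread over the whole graph. Indeed, no face
contains two zeros of $f$, since they would be the two ends of its straight corner.
So one can walk around any zero.
\end{proof}

\subsection{Proof of Theorem \ref{tiling}}

Apply the preceding sections with the colors exchanged, to the graph obtained from
the original one by splitting its white vertices. The free energy becomes $F(-B)$.
Call a jointly ergodic system $(\nu,f,g)$ a {\bf tiled system} of slope $s$ if
\begin{enumerate}
\item $f$ and $\Re g$ are ergodic functions of slopes $s$ and $-s$;
\item $\Re g,\Im g$ form an oriented pair with $\eta_{12}=1$;
\item the tiles have disjoint interiors.
\end{enumerate}
Here $\Im g$ is taken modulo positive scaling and addition of multiples of $\Re g$.

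In a tiled system $P_w$ is strictly convex. For it is assembled from triangles of
one orientation, and the angles of all triangles in a face add up to $\pi$. A face
of the original graph has at least two white vertices, so each angle of $P_w$ lies
in $(0,\pi)$. Its exterior angles add up to $2\pi$.

For periodic weights, take a Bloch function $\phi$ with non-real character $\chi$.
There is a Bloch function $g$ on black vertices with character $\chi^{-1}$. Give
both independent uniform phases, put $f=\Re\phi$, and pass to an ergodic component.
Condition 1 holds. Condition 2 follows from Lemma \ref{pair}, after conjugating
$g$ if necessary.

To check condition 3, write $f=(\phi+\bar\phi)/2$. The increments of $\psi$ split
into a periodic closed form and a closed form with a non-trivial unitary character.
The second has a bounded primitive. So $\psi$ is a linear map plus a bounded one.
The tiles have one orientation, and the total area of those from $\Lambda_n$ grows
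like $n^2$. Hence the linear map is invertible. The number of tiles from
$[-n,n]^2$ covering a generic point is the absolute winding number of the image of
the boundary about that point. This is $1$ for large $n$, which gives condition 3.

Now consider a sequence of tiled systems, with weights converging as in Lemma
\ref{limit} and slopes converging to an interior point $s$. The growth vectors are
bounded, so Lemma \ref{limit} applies to both $f_k$ and $\Re g_k$. Normalize
$\Im g_k$ as in Lemma \ref{harnack}, and regard its values as points of
$[-\infty,\infty]$. By Skorokhod's theorem we may assume that a subsequence of the
systems converges almost surely. By Lemmas \ref{irreducible} and \ref{harnack}, the
limit $g$ is finite and its triangles are non-degenerate. The angle sums and the
disjointness of the tiles then pass to the limit. So almost every ergodic component
of the limit is a tiled system of slope $s$.

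In the proof of Lemma \ref{allslopes} we may move the characters slightly so that
they are non-real. By continuity of the gradient of each periodic free energy, we
can do this with the slopes still tending to $s$. Thus $\nu$ has a tiled system of
every interior slope. Using these systems in the proof of Lemma \ref{exist} gives
one with growth vector $B$. \hfill$\square$

\medskip
When $f$ is nowhere zero, the result is a T-graph in the sense of \cite{KS}. To see
this, count straight corners in the original graph. A black vertex of degree $d$
has at most $d-2$, and each face has at least one. By Euler's formula and
stationarity, equality holds everywhere. So each segment is traversed once in each
direction and is lined with tiles on both sides. Each $\psi(v)$ is interior to a
segment, and the tiles with a corner at $v$ fill one side of it there. The tiles
therefore cover an open set. As they do not overlap, the open segments are
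disjoint, and each ends in the interior of another. This completes the proof of
Theorem \ref{main}.

\end{document}
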